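\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\E{\mathbb E}\def\N{\mathbb N}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\T{\mathbb T}\def\Z{\mathbb Z}
\def\bb{\mathbf b}\def\bh{\mathbf h}\def\bx{\mathbf x}\def\by{\mathbf y}\def\bz{\mathbf z}
\def\bG{\mathbf G}\def\bL{\mathbf L}\def\bR{\mathbf R}
\def\balp{\boldsymbol\alpha}\def\bbet{\boldsymbol\beta}\def\bgam{\boldsymbol\gamma}
\def\blam{\boldsymbol\lambda}\def\bxi{\boldsymbol\xi}
\def\calA{\mathcal A}\def\calH{\mathcal H}\def\calV{\mathcal V}\def\frm{\mathfrak m}\def\frs{\mathfrak s}
\def\eps{\varepsilon}\def\le{\leqslant}\def\ge{\geqslant}\def\d{\,{\rm d}}
\DeclareMathOperator{\vol}{vol}

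\title[Diagonal forms on hypersurfaces]{Diagonal forms on lower-degree hypersurfaces in fewer than $k^2$ variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the expected asymptotic formula for the common zeros of a diagonal form of degree $k$ and an arbitrary non-singular form of fixed degree $d$ in $k^2-3k+o(k)$ variables. The previous bound, due to Brandes and Parsell, is asymptotic to $2^d(2d+1)k^2$. The same number of variables suffices for any fixed number of forms of degree $d$, provided that the codimension of their singular locus exceeds a constant independent of $k$.
\end{abstract}
\maketitle

\section{Introduction}

The number of variables that the circle method demands of a Diophantine equation depends heavily on its shape. For a diagonal form it grows quadratically with the degree, and for a general form it grows exponentially. This paper concerns systems in which both types occur, and asks how the two costs combine.

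Let $F(\bx)=a_1x_1^k+\dots+a_sx_s^k$ with non-zero integers $a_i$, and let $G_1,\dots,G_\rho\in\Z[x_1,\dots,x_s]$ be forms of degree $d$, where $2\le d<k$. Denote by $N_{F,\bG}(X)$ the number of their common integral zeros in $[-X,X]^s$. One expects that
\begin{equation}\label{asymp}
N_{F,\bG}(X)=X^{s-k-\rho d}\bigl(\mathcal C_{F,\bG}+O(X^{-\nu})\bigr)
\end{equation}
for some $\nu>0$, where $\mathcal C_{F,\bG}$ is the product of the local densities. For $\rho=1$, let $\frs_0(d;k)$ be the least number such that \eqref{asymp} holds for all $F$ and all non-singular $G$ in more than $\frs_0(d;k)$ variables.

The natural benchmark is the equation $F(\bx)=0$ on its own, for which Wooley \cite[Corollary 14.7]{W19} obtains the asymptotic formula when
\begin{equation}\label{wooley}
s\ge k^2-k+2\lfloor\sqrt{2k+2}\rfloor-1.
\end{equation}
A second diagonal equation costs little, since Vinogradov's mean value theorem \cite{BDG,W19} handles such a pair when $s>k(k+1)$. At the other extreme, Browning and Heath-Brown \cite{BHB} treat two general forms, and their work gives
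\begin{equation}\label{bhb}
\frs_0(d;k)\le(d+2)(k-1)2^{k-1}+d2^{d-1}.
\end{equation}
Yeon \cite{Y} has recently lowered this to $3(k-1)2^{k-1}+(d-1)2^d$ for $k\ge5d$.

The mixed problem was introduced by Brandes and Parsell \cite{BP}. Their Theorem 1.1 shows that
\begin{equation}\label{bp}
\frs_0(d;k)\le2^d(2d+1)k^2+O_d(k).
\end{equation}
Theorin Johansson has since improved their theorem when $k=d+1$, obtaining $\frs_0(k-1;k)\le2^{k-1}(2k-1)$ \cite{TJ1}. She has also sharpened its block-diagonal version \cite{TJ2}, which in the diagonal case again yields \eqref{bp}. In these bounds the hypersurface multiplies the cost of the diagonal equation by a factor exponential in $d$. Even for a quadric, the leading term is $20k^2$. We remove this factor altogether.

\begin{theorem}\label{T1}
For each fixed $d\ge2$ one has
\[
\frs_0(d;k)\le k^2-3k+o(k)\qquad(k\to\infty).
\]
\end{theorem}

Neither of the two leading terms depends on $d$. In particular, for large $k$ the condition \eqref{wooley} remains sufficient, with room to spare, when the variables are confined to an arbitrary smooth hypersurface of degree $d$. The two degrees can therefore be separated completely.

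\begin{corollary}\label{C1}
For each $d\ge2$ there is a constant $C(d)$ such that
\[
\frs_0(d;k)\le\max\{k^2-2k,\,C(d)\}\qquad\text{for all }k>d.
\]
\end{corollary}

Our method applies equally to several forms of degree $d$, and these may be very singular. Let $\calV^*(\bG)\subseteq\C^s$ be the set on which the Jacobian matrix of $G_1,\dots,G_\rho$ has rank less than $\rho$.

\begin{theorem}\label{T2}
Let $d\ge2$, $\rho\ge1$ and $0<\kappa<1$. There is a constant $C=C(d,\rho,\kappa)$ such that \eqref{asymp} holds whenever
\[
k\ge C,\qquad s\ge k^2-(3-\kappa)k\qquad\text{and}\qquad s-\dim\calV^*(\bG)\ge C.
\]
The constant $\mathcal C_{F,\bG}$ is positive if the system has a non-singular zero over $\R$ and over every $\Q_p$.
\end{theorem}

By comparison, the corresponding theorem of \cite{BP} needs about $2^d((\rho+1)d+1)k^2$ variables. Our results have two limitations. The constant $C$ comes from a regularisation process and is very large, so we do not improve the known bounds for small $k$. Also, the leading term $k^2$ is inherited from Vinogradov's mean value theorem, and is far above the value $2(k+\rho d)$ suggested by square-root cancellation.

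We now outline the proof. The factor $2^d$ in \eqref{bp} arises because Weyl differencing is applied for a fixed value of the frequency $\alpha$ attached to $F$. We integrate over $\alpha$ first. Differencing $j$ times then produces $2^j$ independent frequencies, attached to $2^j$ translates of $x^k$, and one set of about $k^2$ variables controls all of them at once. The loss is now a power of $X$ whose exponent is independent of $k$. (Yeon \cite{Y} also differences with an integral kept inside, in his case the one attached to the lower degree.)

If $G$ is far from diagonal, a bounded number of its variables recover this loss through a bilinear estimate. In general, we write $\bG$ in terms of boundedly many forms, each of which is either diagonal or far from diagonal. Decompositions of this type go back to Schmidt \cite{Sch}, and were combined with bilinear estimates by Cook and Magyar \cite{CM}. The algebraic fact that we need, Lemma \ref{Lcross}, is related to Zhao's off-diagonal rank for quadratic forms \cite{Z} and to Karam's work on the disjoint rank of tensors \cite{K}.

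What remains is a minor arc moment of a Weyl sum twisted by a polynomial of degree $d$. Wooley \cite{W12} saves a factor $X$ in such moments by averaging over translations. We average over dilations as well and save almost $X^2$, which accounts for the term $-3k$.

\medskip
\textbf{Plan of the paper.} Section \ref{S2} contains the estimates for Weyl sums, and Section \ref{S3} the decomposition of $\bG$. The minor and major arcs are treated in Sections \ref{S4} and \ref{S5}, and the theorems are deduced in Section \ref{S6}.

\medskip
\textbf{Notation.} We write $\T=\R/\Z$ and $e(x)=e^{2\pi ix}$, and use $\oint$ for integration over a full torus. The symbol $\E$ denotes an average over integer points, with $\E_{z\le Z}$ referring to $1\le z\le Z$. For vectors, $|\cdot|$ is the maximum norm and $\|\cdot\|$ the distance to the nearest integer vector. For $\blam\in\T^n$ put
\[
\calH_j(\blam)=\min_{q\in\N}\max\{q,\,X^j\|q\blam\|\},
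\]
so that
\begin{equation}\label{vol}
\vol\{\blam\in\T^n:\calH_j(\blam)\le Q\}\ll Q^{n+1}X^{-jn}.
\end{equation}
We set $\frm(\theta)=\{\alpha\in\T:\calH_k(\alpha)>X^\theta\}$. The number $X$ is large, and estimates involving $\eps$ hold for every $\eps>0$. Outside Section \ref{S3}, implied constants may depend on $\eps$, $\kappa$ and the forms, but not on anything that varies with $X$.

\section{Mean values and large values of Weyl sums}\label{S2}

In this section $q$ and $Z$ are natural numbers with $qZ\le X$, and $P$ denotes a real polynomial. Put
\[
w(\alpha;y,n,Y)=\sup_{\deg P\le d}\bigl|\E_{z\le Y}\,e\bigl(\alpha(y+nz)^k+P(z)\bigr)\bigr|,\qquad
W(\alpha)=\E_{|y|\le2X}\,w(\alpha;y,q,Z).
\]
Our aim is the following estimate.

\begin{theorem}\label{TW}
Let $0<\kappa<1$. There is a number $\delta=\delta(d,\kappa)\in(0,1)$ with the following property. If $k$ is large in terms of $d$ and $\kappa$, and if $t\ge k^2-(3-\kappa)k$ and $Z\ge X^{1-\delta}$, then
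\[
\int_{\frm(1/3)}W(\alpha)^t\d\alpha\ll X^{-k-\delta}.
\]
\end{theorem}

We use the decoupling theorem of Bourgain, Demeter and Guth \cite{BDG} in the following form. Let $1\le r\le k$ and $p=r(r+1)$. Suppose that $\psi_1,\dots,\psi_r$ are real polynomials of degree at most $k$, and that all coefficients of $\psi_j(t)-t^j$ are sufficiently small in terms of $k$. Then, uniformly in the $\psi_j$ and in $L\in\N$,
\begin{equation}\label{dec}
\#\Bigl\{\mathbf t\in([0,1]\cap L^{-1}\Z)^p:\sum_{i=1}^p(-1)^i\psi_j(t_i)=0\ \ (1\le j\le r)\Bigr\}\ll L^{p/2+\eps}.
\end{equation}
This is \cite[Lemma 3.6]{GLYZ}, applied to exponential sums smoothly truncated to arbitrarily large balls. The case $\psi_j(t)=t^j$ is Vinogradov's mean value theorem.

We also need two elementary bounds. The coefficients of a non-negative trigonometric polynomial are bounded by its mean. Hence, for even $p$ and any weights $c(z)$,
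\begin{equation}\label{sup}
\sup_{\deg P\le j}|\E_{z\le Z}\,c(z)e(P(z))|^p\ll Z^{j(j+1)/2}\oint|\E_{z\le Z}\,c(z)e(\gamma_1z+\dots+\gamma_jz^j)|^p\d\bgam.
\end{equation}
Next, for $0<|y|\le3X$ put $\Lambda(y)=3X(y,q)/|y|$. Then $\Lambda(y)\ge(y,q)\ge1$, and the divisor estimate gives
\begin{equation}\label{Lam}
\sum_{0<|y|\le3X}\Lambda(y)\ll X^{1+\eps}.
\end{equation}

The first lemma extends the Hua-type estimates of Bourgain \cite{Bo} and Wooley \cite[\S14]{W19} to several translates of $x^k$. The moment required does not grow with their number.

\begin{lemma}\label{Lhua}
Suppose that $m\ge1$, $m+d\le r\le k$ and $Z^{m+1}\ge X^m$. Let $u_1,\dots,u_m$ be distinct integers with $0<|u_l|\le3X$, and let $|c(z)|\le1$. Then
\begin{multline*}
\oint\sup_{\deg P\le d}\Bigl|\E_{z\le Z}\,c(z)e\Bigl(\sum_{l=1}^m\alpha_l(u_l+qz)^k+P(z)\Bigr)\Bigr|^{r(r+1)}\d\balp\\
\ll X^{-mr+m(m-1)/2+\eps}(X/Z)^{m(m+d)}\prod_{l=1}^m\Lambda(u_l)^k.
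\end{multline*}
\end{lemma}

\begin{proof}
Put $p=r(r+1)$ and $v_l=u_l/q$. For $1\le z_1,\dots,z_p\le Z$ write
\[
\pi_j=\sum_{i=1}^p(-1)^iz_i^j,\qquad \Sigma(T)=\sum_{i=1}^p(-1)^i(T+z_i)^k=\sum_{j=1}^k\binom kj\pi_jT^{k-j}.
\]
By \eqref{sup} and orthogonality, the integral is $O(Z^{d(d+1)/2-p}M)$, where $M$ counts the $\bz$ with $\pi_1=\dots=\pi_d=0$ and $\Sigma(v_1)=\dots=\Sigma(v_m)=0$.

We first show that there are $O(Z^{p/2+\eps})$ solutions with prescribed values of $\pi_1,\dots,\pi_{r-m}$. By orthogonality it suffices to take these values to be zero. Let $c_0$ be small in terms of $k$. Decomposing dyadically according to the distance from the points $-v_l$, we split $[1,Z]\cap\Z$ into $O(\log2Z)$ pieces. Each is a single point or an interval $[z_0,z_0+L]$ with $1\le L\le c_0|z_0+v_l|$ for all $l$. By Minkowski's inequality we may confine all variables to one such interval.

Put $z=z_0+Lt$ and $\zeta_l=L/(z_0+v_l)$. The space spanned by $1,z,\dots,z^{r-m}$ and the $(z+v_l)^k$ is also spanned by $1,t,\dots,t^{r-m}$ and
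\[
\sum_{j=r-m+1}^k\binom kj\zeta_l^{\,j-(r-m+1)}t^j\qquad(1\le l\le m).
\]
The $\zeta_l$ are distinct and $O(c_0)$. On taking divided differences with respect to $\zeta_1,\dots,\zeta_m$ and normalising, we obtain a basis $1,\psi_1,\dots,\psi_r$ in which $\psi_j(t)-t^j$ has coefficients $O(c_0)$. The claim now follows from \eqref{dec}.

It remains to count the possible values of $\pi_{d+1},\dots,\pi_{r-m}$. By Gauss's lemma,
\[
\Sigma(T)=\Bigl(\prod_{l=1}^m\frac{qT-u_l}{(u_l,q)}\Bigr)\sum_{j=d+1}^{k-m}b_jT^{k-m-j}\qquad(b_j\in\Z).
\]
The constant term of the first factor has modulus $U=\prod_l3X/\Lambda(u_l)$, and $\Sigma(ZT)$ has coefficients $O(Z^k)$. The height of a product of polynomials of bounded degree is comparable to the product of their heights, so $b_j\ll Z^{m+j}/U$. Also $Z^{m+j}\gg U$. Since $b_{d+1},\dots,b_{r-m}$ determine $\pi_{d+1},\dots,\pi_{r-m}$, we obtain
\[
M\ll Z^{p/2+\eps}\prod_{j=d+1}^{r-m}\frac{Z^{m+j}}U=Z^{p-(m+d)(m+d+1)/2+\eps}\,U^{-(r-m-d)}.
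\]
The integral is therefore $O(Z^{-md-m(m+1)/2+\eps}U^{-(r-m-d)})$, which implies the lemma.
\end{proof}

Take $m=1$, and suppose that $Z\ge X^{1/2}$, $d<r\le k$ and $r(r+1)\ge k$. Minkowski's inequality and \eqref{Lam}, with a trivial bound for $y=0$, then give
\begin{equation}\label{Whua}
\oint W(\alpha)^{r(r+1)}\d\alpha\ll X^{-r+\eps}(X/Z)^{d+1}.
\end{equation}

For the rest of the section we put
\[
\sigma=\kappa/8,\qquad J=d+\lceil8/\sigma\rceil,\qquad\delta=\sigma/(8J),\qquad p=k(k+1),
\]
and assume that $Z\ge X^{1-\delta}$ and that $k$ is large. Thus $q\le X^\delta$. Given $\eta$ with $X^{-1/k}\le\eta\le1$, let $\calA=\{\alpha\in\T:W(\alpha)\ge\eta\}$. Dilation by a prime $\ell$ can identify frequencies which differ by a multiple of $\ell^{-J}$. The next lemma shows that few points of $\calA$ are lost in this way.

\begin{lemma}\label{Lcoset}
Let $\ell$ be a prime with $X^{1-\sigma}<\ell\le2X^{1-\sigma}$. Every coset of $\ell^{-J}\Z/\Z$ contains at most $16\eta^{-3}$ points of $\calA$.
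\end{lemma}

\begin{proof}
Put $H=\lfloor X^\delta\rfloor$. We claim that, for $\ell\nmid b$, $1\le j\le J$ and $\deg P\le d$,
\begin{equation}\label{vdc}
\E_{z\le Z}\,e\bigl(b\ell^{-j}(y+qz)^k+P(z)\bigr)\ll H^{-2^{-J-d}}.
\end{equation}
We use the $q$-analogue of van der Corput's method (compare \cite{HB}). If $|\phi|\le1$, if $\phi$ is supported in $[1,Z]$, and if $nH\le Z$, then
\[
|\E_{z\le Z}\,\phi(z)|^2\ll H^{-1}+\max_{1\le h\le H}|\E_{z\le Z}\,\phi(z+nh)\overline{\phi(z)}|.
\]
Apply this $j-1$ times with $n=\ell$ and $d+1$ times with $n=1$. The polynomial $P$ disappears, leaving a sum of $e(\varphi(z)/\ell)$ over an interval. Here $\varphi\in\Z[z]$ has degree $k-j-d\ge1$, and its leading coefficient is prime to $\ell$ because $\ell>\max\{k,q,H\}$. By Weil's bound the normalised sum is $O(\ell^{-1/2}+\ell/Z)=O(H^{-1})$. This proves \eqref{vdc}. Since $k$ is large, the left side of \eqref{vdc} has modulus at most $\eta^2/8$.

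Suppose now that a coset contains $M$ points of $\calA$. Each of them satisfies $w(\alpha;y,q,Z)\ge\eta/2$ for a proportion at least $\eta/2$ of the $y$. Hence one value of $y$ serves $M'\ge\eta M/2$ of them. We obtain $M'$ unimodular functions $e(\alpha(y+qz)^k+P_\alpha(z))$ whose means, for suitable constant terms of the $P_\alpha$, are real and at least $\eta/2$. Their pairwise correlations are bounded by \eqref{vdc}. Cauchy's inequality, applied to their sum, gives $(M'\eta/2)^2\le M'+M'^2\eta^2/8$. Thus $M'\le8\eta^{-2}$.
\end{proof}

\begin{lemma}\label{Llarge}
We have
\begin{enumerate}[\rm(a)]
\item $\vol(\calA\cap\frm(1/3))\ll\eta^{-p}X^{-k-1/3+\sigma}$,
\item $\vol(\calA\cap\frm(J+4))\ll\eta^{-p}X^{-k-2+2\sigma}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Denote the set in question by $\calA'$. In case (a) put $L=1$ and $\mathcal L=\{1\}$. In case (b) put $L=X^{1-\sigma}$, and let $\mathcal L$ be the set of primes in $(L,2L]$. In both cases let $Y=\lfloor X^{1-2\delta}/L\rfloor$, so that $Y^J\ge X^4$. For $\ell\in\mathcal L$ we write $n=q\ell$, and note that $nY\le X$. Sums over $y$ will be restricted by $0<|y|\le3X$ and $(y,\ell)=1$.

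\emph{Step 1: reduction to a spacing problem.} Shifting the summation variable by $\ell z'$ and averaging over $z'\le Y$, we find that
\[
w(\alpha;y,q,Z)\le\E_{z\le Z}\,w(\alpha;y+qz,n,Y)+O(X^{-\delta}).
\]
The error term and the excluded values of $y$ contribute $o(\eta)$ to $W(\alpha)$. So $\eta X\ll\sum_yw(\alpha;y,n,Y)$ for $\alpha\in\calA$, and H\"older's inequality with \eqref{Lam} gives
\begin{equation}\label{hold}
\eta^pX\ll X^\eps\sum_y\Lambda(y)^{1-p}w(\alpha;y,n,Y)^p.
\end{equation}
Put
\[
f^*(\bgam)=Y^{-1}\max_{Y'\le Y}\Bigl|\sum_{z\le Y'}e(\gamma_1z+\dots+\gamma_kz^k)\Bigr|.
\]
Completion of the sum and Vinogradov's mean value theorem show that $\oint f^*(\bgam)^p\d\bgam\ll Y^{-p/2+\eps}$. By partial summation, $f^*$ changes by at most a constant factor when each $\gamma_j$ moves by at most $Y^{-j}$. Hence
\[
w(\alpha;y,n,Y)^p\ll Y^{p/2}\int f^*(\bgam)^p\d\bgam,
\]
the integral being over those $\bgam\in\T^k$ for which
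\begin{equation}\label{box}
\Bigl\|\gamma_j-\binom kj\alpha n^jy^{k-j}\Bigr\|\le Y^{-j}\qquad(d<j\le k).
\end{equation}
Let $\calA_{\bgam}(y,\ell)$ be the set of $\alpha\in\calA'$ satisfying \eqref{box}. On integrating \eqref{hold} over $\calA'$ and summing over $\ell$, we obtain
\begin{equation}\label{overlap}
\eta^pXL\vol\calA'\ll X^\eps\sup_{\bgam}\sum_{\ell\in\mathcal L}\sum_y\Lambda(y)^{1-p}\vol\calA_{\bgam}(y,\ell).
\end{equation}
We fix $\bgam$ from now on.

\emph{Step 2: the measure of one set.} Write $g=(y,n)=(y,q)$. Suppose that $\xi\in\R$ and $M\le X^2$ satisfy $\|\xi n^jy^{k-j}\|\ll MY^{-j}$ for $J\le j\le k$. The nearest integers $m_j$ to $\xi n^jy^{k-j}$ then satisfy $nm_j-ym_{j+1}\ll XMY^{-J}\le X^{-1}$. So $nm_j=ym_{j+1}$ for $J\le j<k$, and $(y/g)^{k-J}$ divides $m_J$. Dividing by this number gives
\begin{equation}\label{dio}
\|\xi n^Jg^{k-J}\|\ll MY^{-J}X^{J-k}\Lambda(y)^k.
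\end{equation}

If $\alpha,\alpha'\in\calA_{\bgam}(y,\ell)$, this applies with $\xi=k!(\alpha-\alpha')$ and $M=1$. For fixed $\alpha'$, it confines $\alpha$ to a set of measure $O(Y^{-J}X^{J-k}\Lambda(y)^k)$ which is a union of cosets of $\ell^{-J}\Z/\Z$. The set $\calA$ occupies a proportion at most $16\eta^{-3}\ell^{-J}$ of each coset, by Lemma \ref{Lcoset} in case (b) and trivially in case (a). As $\ell Y\gg X^{1-2\delta}$ and $\eta^{-3}\le X^\delta$, it follows that
\begin{equation}\label{one}
\vol\calA_{\bgam}(y,\ell)\ll X^{-k+(2J+1)\delta}\Lambda(y)^k.
\end{equation}

\emph{Step 3: the number of sets.} Suppose that $\calA_{\bgam}(y,\ell)$ is non-empty for exactly $R\ge1$ pairs. Fix one of them for which $\Lambda=\Lambda(y)$ is least, and fix $\alpha\in\calA_{\bgam}(y,\ell)$. By \eqref{one}, the double sum in \eqref{overlap} is
\begin{equation}\label{double}
\ll X^{-k+(2J+1)\delta}R\Lambda^{1-p+k}.
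\end{equation}
Let $\alpha'\in\calA_{\bgam}(y',\ell')$ and $n'=q\ell'$. For $d<j\le k$, the number
\[
\theta_j=k!(\alpha n^jy^{k-j}-\alpha'n'^jy'^{k-j})
\]
satisfies $\|\theta_j\|\ll Y^{-j}$. Moreover $n(n'\theta_{j-1}-y'\theta_j)=\xi n^jy^{k-j}$, where $\xi=k!\alpha(n'y-ny')$. So \eqref{dio} applies with $M=nX$, and gives
\begin{equation}\label{two}
\|\alpha\,k!\,n^Jg^{k-J}(n'y-ny')\|\ll nXY^{-J}X^{J-k}\Lambda^k.
\end{equation}

In case (b), distinct pairs have $n'y\ne ny'$, since $y/\ell$ and $y'/\ell'$ are reduced fractions. If $R\ge2$, then \eqref{two} shows that $X^{J+4}<\calH_k(\alpha)\ll X^{J+2}\Lambda^k$. Trivially $R\ll X^2$, so $R\ll\Lambda^k$ in any event.

In case (a), put $D=k!\,q^{J+1}g^{k-J}$ and $V=X^{(2J+1)\delta}\Lambda^k$, so that $D\ll V$. We claim that $R\ll VX^{2/3}$, and may assume that $R\ge2$ and $V\le X$. By \eqref{two} there are $R$ integers $h$ with $|h|\le6X$ and $\|\alpha Dh\|\ll VX^{1-k}$. If $c_h$ is the nearest integer to $\alpha Dh$, then $hc_{h'}-h'c_h\ll X^{3-k}$. The fractions $c_h/h$ with $h\ne0$ therefore coincide. Let $b$ be their reduced denominator. Every $h$ is a multiple of $b$, so $b\ll X/R$. The largest $|h|$ is $\gg Rb$, so $\|\alpha Db\|\ll VX^{1-k}/R$. Thus $X^{1/3}<\calH_k(\alpha)\ll VX/R$, as claimed.

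Both parts follow on inserting these bounds for $R$ into \eqref{double} and \eqref{overlap}, since $p>2k$ and $(4J+2)\delta<\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TW}]
As $W\le1$, we may take $t=k^2-(3-\kappa)k=p-(4-\kappa)k$. Choose an integer $\Delta>2$, depending only on $\kappa$, for which
\[
\lambda=\frac{\Delta+2}{2\Delta-4}\qquad\text{satisfies}\qquad(4-\kappa)\lambda\le2-3\sigma.
\]
This is possible because $(4-\kappa)/2=2-4\sigma$, and it implies that $\lambda<1$. With $r=k-\Delta$ and $k$ large, we have $t-r(r+1)\ge(2\Delta-4)k$. By \eqref{Whua}, the set on which $W\le X^{-\lambda/k}$ contributes
\[
\ll X^{-\Delta-2}X^{-k+\Delta+1}=X^{-k-1}.
\]

Split the remaining $\alpha\in\frm(1/3)$ into $O(\log X)$ sets on which $\eta\le W<2\eta$, with $\eta\ge X^{-\lambda/k}$. By Lemma \ref{Llarge}(b), the part of such a set inside $\frm(J+4)$ contributes
\[
\ll\eta^{t-p}X^{-k-2+2\sigma}\le X^{-k-\sigma}.
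\]
The other part has measure $O(X^{2J+8-k})$ by \eqref{vol}. We take the geometric mean of this bound and Lemma \ref{Llarge}(a), with weights $1-t/p\le4/k$ and $t/p$. For large $k$ the resulting contribution is
\[
\ll X^{-k+4(2J+8)/k-(1/3-\sigma)t/p}\ll X^{-k-\sigma}.
\]
Since $\delta<\sigma$, the theorem follows.
\end{proof}

\section{Separating the diagonal part}\label{S3}

In this section all constants are independent of the forms and of the number of variables. For a complex form $f$ of degree $j\ge2$, let $B(f)$ be the codimension of the cone $\{\nabla f=0\}$, with $B(0)=0$. The following properties are standard consequences of the dimension theorems for intersections and fibres.

The function $B$ is subadditive and does not increase under linear substitutions. The condition $B(f)\le t$ is Zariski closed, and is invariant under scaling and under automorphisms of $\C$. A product of two forms of positive degree has $B\le2$, so setting one variable equal to zero lowers $B$ by at most $2$. For a diagonal form, $B$ is the number of non-zero coefficients.

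We also use the following theorem of Lampert and Ziegler \cite{LZ}, which builds on \cite{Sch} and holds even with a linear bound \cite{BL}.
\begin{itemize}
\item[(S)] \emph{A rational form $f$ of degree $j\ge2$ with $B(f)\le t$ is a sum of $O_{j,t}(1)$ products of two rational forms of positive degree.}
\end{itemize}
Write $\partial_v$ for the derivative in the direction $v$. Taking $v$ to annihilate the linear factors in (S), we obtain the following.
\begin{itemize}
\item[(S$'$)] \emph{If in addition $j\ge3$, then $B(\partial_vf)=O_{j,t}(1)$ for all $v$ in a rational subspace of codimension $O_{j,t}(1)$.}
\end{itemize}

For rational $f$, let $B^*(f)$ be the minimum of $B(f-D)$ over rational diagonal forms $D$ of the same degree. This function is also subadditive, and drops by at most $2$ when a variable is set equal to zero. For a set $I$ of indices, $f|_I$ is obtained by setting the variables outside $I$ equal to zero. For disjoint sets $I$ and $J$ we call
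\[
f_{I,J}=f|_{I\cup J}-f|_I-f|_J
\]
the \emph{cross part} of $f$.

\begin{lemma}\label{Lcross}
For $j\ge2$ and $n,t\in\N$ there is a constant $C_1=C_1(j,n,t)$ with the following property. Let $V$ be an $n$-dimensional space of rational forms of degree $j$, such that $B^*(f)>C_1$ for all non-zero $f\in V$. Then there are disjoint sets $I,J$ of size at most $C_1$ such that $B(f_{I,J})>t$ for all non-zero $f\in V\otimes\C$.
\end{lemma}

\begin{proof}
We first reduce to the case $n=1$ in the same degree. Let $V(I,J)$ be the span of those $f\in V\otimes\C$ with $B(f_{I,J})\le t$. All its elements satisfy $B(f_{I,J})\le nt$, and it can only shrink when $I$ and $J$ are enlarged. It is invariant under automorphisms of $\C$, and so is defined over $\Q$. If it is non-zero, choose a rational $f\ne0$ in it. The case $n=1$, applied with the variables in $I\cup J$ set equal to zero, provides bounded sets $I',J'$ of new variables with $B(f_{I',J'})>nt$. Then $f\notin V(I\cup I',J\cup J')$. Starting from $I=J=\emptyset$, we reach $V(I,J)=0$ in at most $n$ steps.

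For $n=1$ we use induction on $j$. Suppose that $B(f_{I,J})\le t$ for all disjoint $I,J$ of size at most $C_1$, where $C_1$ is large. We must show that $B^*(f)=O(1)$. Here and below, implied constants depend only on $j$ and $t$.

We begin with a remark on square matrices. Let $A_{I,J}$ be a non-singular submatrix of $A$ with disjoint row and column sets, of maximal size $r$. For distinct $a,b\notin I\cup J$ the bordered minor vanishes, so $A_{a,b}=A_{a,J}A_{I,J}^{-1}A_{I,b}$. Hence $A$ differs from a diagonal matrix by a matrix of rank at most $5r$. This settles the case $j=2$. Now let $j\ge3$, and assume the full lemma in degree $j-1$.

\emph{Step 1: most derivatives are nearly diagonal.} Let $I,J$ be disjoint sets, with $C_1$ large in terms of their size. The linear map $v\mapsto(\partial_vf)|_{I\cup J}$ has rank at most $|I\cup J|^{j-1}$. So there are a set $K\supseteq I\cup J$ of size at most $C_1$ and a linear map $\pi:\Q^s\to\Q^K$ such that $v$ and $\pi v$ always have the same image. Then
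\[
(\partial_vf)_{I,J}=(\partial_{\pi v}(f_{I,K\setminus I}))_{I,J}.
\]
By (S$'$), this form has $B\le t_0$ for all $v$ in a subspace of codimension less than $n_0$, where $t_0$ and $n_0$ depend only on $j$ and $t$. Put $t_1=C_1(j-1,n_0,t_0)$. The induction hypothesis now shows that every $n_0$-dimensional subspace of $\Q^s$ contains a vector $v\ne0$ with $B^*(\partial_vf)\le t_1$.

Let $r\le n_0$ be maximal such that some $r$-dimensional subspace $U$ has $B^*(\partial_uf)>3^{n_0-r}t_1$ for all its non-zero elements. Then $r<n_0$. Put $t_2=3^{n_0-r-1}t_1$. By maximality, each $v\in\Q^s$ admits $u(v)\in U$ with $B^*(\partial_{v-u(v)}f)\le t_2$. The derivative along $u(v+w)-u(v)-u(w)$ has $B^*\le3t_2$, so this vector vanishes. Thus $u$ is additive, and hence linear. Its kernel $U_0$ has codimension less than $n_0$, and for each $v\in U_0$ we may choose $\phi(v)\in\Q^s$ with
\[
B\Bigl(\partial_vf-\sum_i\phi_i(v)x_i^{j-1}\Bigr)\le t_2.
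\]

\emph{Step 2: $\phi$ is nearly linear.} The vector $\phi(v+w)-\phi(v)-\phi(w)$ has at most $3t_2$ non-zero entries. We use the majority argument of Blum, Luby and Rubinfeld \cite{BLR}. Being abelian, $U_0$ carries a translation-invariant, finitely additive probability measure $\mathbb P$ defined on all subsets. Put
\[
S_i=\bigl\{v\in U_0:\mathbb P\{w:\phi_i(v+w)-\phi_i(w)\ne\phi_i(v)\}<1/6\bigr\}.
\]
Each $v$ lies outside at most $18t_2$ of these sets. Hence $\mathbb P(S_i)>1/2$ for all but at most $36t_2$ indices $i$.

For such an index, every $v\in U_0$ is a difference of two elements of $S_i$. So $w\mapsto\phi_i(v+w)-\phi_i(w)$ takes one value $A_i(v)$ with probability exceeding $2/3$. Any three events of such probability intersect, which shows that $A_i$ is additive. Also $A_i=\phi_i$ on $S_i$. Put $A_i=0$ for the other indices, and extend linearly to $\Q^s$. We obtain a rational matrix $A$ with
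\begin{equation}\label{lin}
B\Bigl(\partial_vf-\sum_i(Av)_ix_i^{j-1}\Bigr)=O(1)\qquad(v\in U_0).
\end{equation}

\emph{Step 3: $A$ is nearly diagonal.} Let $I,J$ be disjoint and of size at most $C_1$. If $v$ is supported on $J$, then $(\partial_vf)|_I=(\partial_v(f_{I,J}))|_I$. By (S$'$) and \eqref{lin}, the vector $A_{I,J}v$ has $O(1)$ non-zero entries for all $v$ in a subspace of $\Q^J$ of codimension $O(1)$. A linear space of such vectors has dimension $O(1)$, so $A_{I,J}$ has rank $O(1)$. As $C_1$ is large, the same bound holds for disjoint sets of any size. By the remark above, $A$ agrees with a diagonal matrix $\operatorname{diag}(c_i)$ on a subspace of codimension $O(1)$.

Put $g=f-j^{-1}\sum c_ix_i^j$. Then $B(\partial_vg)=O(1)$ for all $v$ in a rational subspace of codimension $O(1)$, and by closedness for all complex points of this subspace. The cone $\{(v,\bx):\nabla\partial_vg(\bx)=0\}$ therefore has codimension $O(1)$ in $\C^{2s}$. By Euler's identity, its intersection with the subspace $v=\bx$ is $\{\nabla g=0\}$. Hence $B^*(f)\le B(g)=O(1)$.
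\end{proof}

\begin{lemma}\label{Lreg}
Let $\Phi:\N\to\N$ be any function. There is a constant $C_2=C_2(d,\rho,\Phi)$ such that, for any forms $G_1,\dots,G_\rho$ of degree $d$, one can find a number $n\le C_2$, pairwise disjoint sets of indices $E,K_j,I_j,J_j$ of total size at most $C_2$, and possibly empty systems $\bL_j,\bR_j$ of integral forms of degree $j$ $(1\le j\le d)$, with the following properties.
\begin{enumerate}[\rm(i)]
\item The systems contain at most $n$ forms in all. Each $G_l$ is a rational polynomial in these forms and the variables $x_i$ with $i\in E$.
\item The forms $\bL_j$ are diagonal. The columns of their coefficient matrix indexed by $K_j$ split into $j(j+1)$ non-singular square matrices.
\item The system $\bR_1$ is empty. For $j\ge2$, every non-trivial complex linear combination $f$ of $\bR_j$ has $B(f_{I_j,J_j})>\Phi(n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
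Let $\Psi$ be a function growing rapidly in terms of $d$ and $\Phi$. Start with $\bR_d=\bG$ and all other systems empty, and let $n$ denote the current number of forms. Suppose that a non-trivial rational combination of some $\bR_j$ has $B^*\le\Psi(n)$. By (S), it is a diagonal form plus a sum of products, whose number is bounded in terms of $d$ and $\Psi(n)$. Delete from $\bR_j$ one form that occurs in the combination. After clearing denominators, add the diagonal form to $\bL_j$, the linear factors to $\bL_1$, and the other factors to the systems $\bR_i$ with $i<j$.

This operation preserves (i) and decreases $(\#\bR_d,\dots,\#\bR_2)$ lexicographically. The new value of $n$ is bounded in terms of the old one. So the process stops with $n$ bounded in terms of $d$, $\rho$ and $\Psi$. We keep this value of $n$.

Next, choose the submatrices in (ii) one after another from unused columns outside $E$, where initially $E=\emptyset$. If this becomes impossible, then a non-trivial combination of some $\bL_j$ involves only variables in $E$ and variables already chosen. Move all of these into $E$, delete from $\bL_j$ one form occurring in the combination, and restart the selection. This happens at most $n$ times, and $O_d(n^2)$ variables are used in all.

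Finally, apply Lemma \ref{Lcross} to $\bR_2,\dots,\bR_d$ in turn, each time setting the variables used so far equal to zero. This is permissible if $\Psi$ grows fast enough, and it gives (iii).
\end{proof}

\section{The circle method: Minor arcs}\label{S4}

From now on we assume the hypotheses of Theorem \ref{T2}, with $C$ sufficiently large. Put
\[
T(\alpha,\bbet)=\sum_{|\bx|\le X}e(\alpha F(\bx)+\bbet\cdot\bG(\bx)),
\qquad\text{so that}\qquad N_{F,\bG}(X)=\oint T(\alpha,\bbet)\d\alpha\d\bbet.
\]
This section is devoted to the following estimate.

\begin{proposition}\label{Pminor}
For some $\nu>0$ one has
\[
\int_{\frm(1/2)}\Bigl|\oint T(\alpha,\bbet)\d\bbet\Bigr|\d\alpha\ll X^{s-k-\rho d-\nu}.
\]
\end{proposition}

We need two general lemmata on exponential sums.

\begin{lemma}\label{Lbirch}
Let $\bR$ consist of at most $n$ integral forms of degree $j\in[2,d]$ in $N$ variables. Let $P$ be a real polynomial of degree less than $j$, and let $\mathcal B\subseteq[-Z,Z]^N$ be a box. Suppose that $1\le Q\le Z$, and that no natural number $b\le Q$ satisfies $\|b\blam\|\le QZ^{-j}$. Then the following hold uniformly in $P$.
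\begin{enumerate}[\rm(a)]
\item If $N-\dim\calV^*(\bR)\ge t$, then
\[
\sum_{\bz\in\mathcal B}e(\blam\cdot\bR(\bz)+P(\bz))\ll Z^{N+\eps}Q^{-t/(2^ddn)}.
\]
\item Let the variables be partitioned into sets $I$ and $J$, and suppose that $B(f_{I,J})>t$ for every non-trivial complex combination $f$ of $\bR$. If $|c_1|,|c_2|\le1$, then
\[
\sum_{\bz\in\mathcal B}c_1(\bz_I)c_2(\bz_J)e(\blam\cdot\bR(\bz)+P(\bz))\ll Z^{N+\eps}Q^{-(t-n)/(2^{d+2}dn)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is a weakened form of \cite[Lemmas 2.5 and 3.3]{Bi}; terms of lower degree disappear in the differencing. For (b), two applications of Cauchy's inequality bound the fourth power of the normalised sum by a normalised sum as in (a), for the system
\[
\bR(\bz_I,\bz_J)-\bR(\bz_I',\bz_J)-\bR(\bz_I,\bz_J')+\bR(\bz_I',\bz_J').
\]
Setting $\bz'=\mathbf 0$ gives the cross part of $\bR$, so every non-trivial combination of the new forms has $B>t$. The locus $\calV^*$ is the union of the singular loci of these combinations, and so has codimension at least $t-n$.
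\end{proof}

The second lemma removes a major arc phase by passing to short progressions, in the spirit of \cite{BHB}.

\begin{lemma}\label{Lcell}
Let $\psi=\sum_l\lambda_lR_l$, where the $R_l$ are fixed integral forms. We regard $\psi$ as a function of $N$ of its variables, any others being fixed integers in $[-X,X]$. Suppose that $q\le Q\le X$ and $\|q\lambda_l\|\le QX^{-\deg R_l}$ for all $l$, and put $Z=\lfloor X/Q\rfloor$. There is a measure $\mu$ on $\T^N$ of mass $O(X^\eps)$ such that, for every function $\phi$,
\[
X^{-N}\Bigl|\sum_{|\bx|\le X}\phi(\bx)e(\psi(\bx))\Bigr|\le\int\E_{|\by|\le2X}\bigl|\E_{\bz\le Z}\,\phi(\by+q\bz)e(\bxi\cdot\bz)\bigr|\d\mu(\bxi).
\]
\end{lemma}

\begin{proof}
Each $\bx$ has exactly $Z^N$ representations $\by+q\bz$ with $|\by|\le2X$ and $1\le\bz\le Z$. The integer $R_l(\by+q\bz)-R_l(\by)$ is divisible by $q$, and as a polynomial in $\bz/Z$ it has coefficients $O(qZX^{\deg R_l-1})$. Thus $\psi(\by+q\bz)-\psi(\by)$ agrees modulo $1$ with a polynomial in $\bz/Z$ having bounded coefficients. After a smooth periodic extension, its exponential is a Fourier series in $\bz/(2Z)$ whose coefficients decay rapidly, uniformly in $\by$.

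The condition $|y_i+qz_i|\le X$ confines $z_i$ to a subinterval of $[1,Z]$, whose Fourier transform is $O(\min\{Z,\|\xi\|^{-1}\})$. We insert these expansions and take $\mu$ to be the convolution of the majorants.
\end{proof}

We now decompose $\bG$. Let $\delta=\delta(d,\kappa/2)$ be given by Theorem \ref{TW}. Apply Lemma \ref{Lreg} with a function $\Phi$ that grows sufficiently fast in terms of $d$ and $\kappa$; the precise requirement appears after \eqref{need}. Then $C_2$ depends only on $d$, $\rho$ and $\kappa$, and we may assume that
\begin{equation}\label{spare}
s-C_2\ge k^2-(3-\kappa/2)k\ge(k-1)(k-2).
\end{equation}
Let $D_L$ and $D_R$ be the sums of the degrees of all forms in the $\bL_j$ and in the $\bR_j$ respectively, and put $D=D_L+D_R\le dn$.

By homogeneity, each $G_l$ is a linear combination of $\bL_d$ and $\bR_d$, plus a polynomial in $\bx_E$ and the forms of lower degree. These $\rho$ linear combinations have independent coefficient vectors. Otherwise, some non-trivial combination of the $G_l$ would be singular wherever $\bx_E$ and the forms of lower degree vanish, and then $s-\dim\calV^*(\bG)\le2C_2$.

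For fixed $\bx_E$, the equations $\bG(\bx)=\mathbf 0$ therefore say precisely that the vector of values of all the $\bL_j$ and $\bR_j$ lies in a certain set of size $O(X^{D-\rho d})$. We detect each such vector by orthogonality. Put $N=s-|E|$ and
\[
S(\alpha,\bgam,\blam)=X^{-N}\sum_{\substack{|x_i|\le X\\ i\notin E}}e\Bigl(\alpha F(\bx)+\sum_j\bgam_j\cdot\bL_j(\bx)+\sum_j\blam_j\cdot\bR_j(\bx)\Bigr).
\]
Proposition \ref{Pminor} will follow once we show, uniformly in $|\bx_E|\le X$, that
\begin{equation}\label{goal}
\int_{\frm(1/2)}\oint|S(\alpha,\bgam,\blam)|\d\bgam\d\blam\d\alpha\ll X^{-k-D-\nu}.
\end{equation}

Set
\[
\delta_1=\frac{\delta}{2^{d+2}(d+2)n},\qquad Q_j=X^{\delta_1(4d)^{-j}}\quad(1\le j\le d).
\]
The \emph{type} of $\blam$ is the largest $j$ for which $\bR_j$ is non-empty and $\calH_j(\blam_j)>Q_j$. If there is no such $j$, the type is $1$. For $\blam$ of type $j$, put $Q=Q_j^{1/(2d)}$ and $Z=\lfloor X/Q\rfloor$, so that $Z\ge X^{1-\delta_1}$. Since $\prod_{i>j}Q_i\le Q$, there is a natural number $q$ with
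\begin{equation}\label{q}
q\le Q,\qquad\|q\blam_i\|\le QX^{-i}\quad(i>j).
\end{equation}
Thus Lemma \ref{Lcell} applies with $\psi=\sum_{i>j}\blam_i\cdot\bR_i$.

\begin{lemma}\label{Ltype1}
The points $\blam$ of type $1$ contribute $O(X^{-k-D-\delta/2})$ to \eqref{goal}.
\end{lemma}

\begin{proof}
Fix such a point. After Lemma \ref{Lcell} has been applied, the sum over $\bz$ factorises. The factor with index $i$ is
\[
\Bigl|\E_{z\le Z}\,e\Bigl(a_i\alpha(y_i+qz)^k+\sum_{j=1}^d\gamma_{i,j}(y_i+qz)^j+\xi_iz\Bigr)\Bigr|,
\]
where $\gamma_{i,j}$ is the coefficient of $x_i^j$ in $\bgam_j\cdot\bL_j$. When $i$ lies outside $K=\bigcup_jK_j$, its average over $y_i$ is at most $W(a_i\alpha)$.

For $i\in K_j$, we take the supremum over twists by polynomials of degree less than $j$. The result does not depend on $\bgam_1,\dots,\bgam_{j-1}$. By \eqref{sup} and Vinogradov's mean value theorem,
\[
\oint\sup_{\deg P<j}|\E_{z\le Z}\,c(z)e(\theta z^j+P(z))|^{j(j+1)}\d\theta\ll Z^{-j+\eps}
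\]
whenever $|c|\le1$. Non-singular integer matrices preserve the measure on a torus. So H\"older's inequality and Lemma \ref{Lreg}(ii) show that the product of the factors in $K_j$ has integral $O(Z^{-j\#\bL_j+\eps})$ over $\bgam_j$, uniformly in the other parameters. Integrating over $\bgam_1,\dots,\bgam_d$ in this order, we obtain
\[
\oint|S(\alpha,\bgam,\blam)|\d\bgam\ll X^\eps Z^{-D_L}\prod_{i\notin E\cup K}W(a_i\alpha).
\]

If $\alpha\in\frm(1/2)$, then $a_i\alpha\in\frm(1/3)$. By \eqref{spare}, H\"older's inequality and Theorem \ref{TW}, the product has integral $O(X^{-k-\delta})$ over $\frm(1/2)$. Finally, $Z^{-D_L}\le X^{-D_L+dn\delta_1}$, and by \eqref{vol} the points of type $1$ have measure $O(X^{-D_R+2n\delta_1})$. As $(d+2)n\delta_1<\delta/2$, the lemma follows.
\end{proof}

\begin{lemma}\label{Ltypej}
If $\blam$ has type $j\ge2$, then $\oint|S(\alpha,\bgam,\blam)|\d\alpha\ll X^{-k-D-1}$.
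\end{lemma}

\begin{proof}
By Lemma \ref{Lcell}, the integral is $O(X^\eps\sup_{\bxi}\E_{\by}\,\mathcal I(\by))$, where
\[
\mathcal I(\by)=\oint\Bigl|\E_{\bz\le Z}\,e(P(\bz))\prod_{i\notin E}c_i(z_i)e\bigl(a_i\alpha(y_i+qz_i)^k\bigr)\Bigr|\d\alpha.
\]
Here $c_i$ is unimodular and depends only on $y_i$, $\xi_i$, $q$ and $\bgam$. The polynomial $P$ is independent of $\alpha$. It equals $q^j\blam_j\cdot\bR_j(\bz)$, with $\bz_E=\mathbf 0$, plus terms of lower degree.

Remove the absolute value by means of a unimodular function of $\alpha$, and bring the integral inside the sum. Then $\mathcal I(\by)=Z^{-N}\sum_{\bz}\phi(\bz)$ for a function $\phi$ supported in $[1,Z]^N$. Put $m=2^j$. Repeated use of Cauchy's inequality gives
\[
\mathcal I(\by)^m\ll Z^{-(j+1)N}\sum_{|\bh_1|,\dots,|\bh_j|<Z}\ \sum_{\bz}\prod_{\omega\in\{0,1\}^j}\phi_\omega(\bz+\omega_1\bh_1+\dots+\omega_j\bh_j),
\]
where $\phi_\omega$ is $\phi$ or $\overline\phi$ according to the parity of $\omega_1+\dots+\omega_j$.

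Each factor carries its own integration variable $\alpha_\omega$, into which we absorb the sign. The polynomial $P$ contributes $e(\pm q^j\blam_j\cdot\boldsymbol\Gamma(\bh_1,\dots,\bh_j))$, where $\boldsymbol\Gamma$ is multilinear and $\boldsymbol\Gamma(\bh,\dots,\bh)=j!\,\bR_j(\bh)$. Write $h^{(i)}\in\Z^j$ for the vector of $i$th coordinates of $\bh_1,\dots,\bh_j$. The sum over $\bz$ factorises, and we find that
\begin{equation}\label{cube}
\mathcal I(\by)^m\ll\oint\Bigl|\E_{\bh_1,\dots,\bh_j}\,e(\pm q^j\blam_j\cdot\boldsymbol\Gamma)\prod_{i\notin E}g_i(\balp;y_i,h^{(i)})\Bigr|\d\balp,
\end{equation}
where
\[
g_i(\balp;y,h)=\E_{z\le Z}\,c_{i,y,h}(z)\,e\Bigl(a_i\sum_\omega\alpha_\omega(u_\omega+qz)^k\Bigr),\qquad u_\omega=y+q\,\omega\cdot h.
\]
The weights $c_{i,y,h}$ are bounded by $1$ and are independent of $\balp$. They vanish unless $|\omega\cdot h|<Z$ for all $\omega$, in which case $|u_\omega|\le3X$.

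In \eqref{cube} we first average over the $h^{(i)}$ with $i\in I_j\cup J_j$, keeping the others fixed. In these variables $\boldsymbol\Gamma$ is a system of forms of degree $j$ plus lower terms. The cross part of these forms specialises to $j!$ times that of $\bR_j$. Moreover, no $b\le Q$ satisfies $\|bq^j\blam_j\|\le QZ^{-j}$, since this would give $\calH_j(\blam_j)\ll Q^{d+1}\le Q_j^{3/4}$. By Lemmata \ref{Lreg}(iii) and \ref{Lbirch}(b), it follows that
\[
\E_{\by}\,\mathcal I(\by)^m\ll X^\eps Q^{-(\Phi(n)-n)/(2^{d+2}dn)}\oint\prod_{i\notin E\cup I_j\cup J_j}V_i(\balp)\d\balp,
\]
where $V_i(\balp)=\E_{y,h}|g_i(\balp;y,h)|\le1$.

Take $r=k-2$ and $p=r(r+1)$, and note that $p\ge2mk$ for large $k$. The $u_\omega$ are distinct and non-zero except for a proportion $O(Z^{-1})$ of the pairs $(y,h)$. For the other pairs we use Lemma \ref{Lhua}, which applies because $\delta_1\le2^{-d-2}$. We have $(X/Z)^{m(m+d)}\le X^m$ and $\prod_\omega\Lambda(u_\omega)^{k/p}\le\sum_\omega\Lambda(u_\omega)$. So Minkowski's inequality and \eqref{Lam} give
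\[
\oint V_i(\balp)^p\d\balp\ll Z^{-p}+X^{-m(k-2)+m(m-1)/2+m+\eps}\ll X^{-m(k-3-m/2)}.
\]
By \eqref{spare} there are at least $p$ factors $V_i$. We apply H\"older's inequality and take $m$th roots, recalling that $m\le2^d$. This yields
\begin{equation}\label{need}
\oint|S(\alpha,\bgam,\blam)|\d\alpha\ll X^{-k+2^d+3}Q^{-(\Phi(n)-n)/(4^{d+1}dn)}.
\end{equation}
Now $Q\ge X^{\delta_1(4d)^{-d-1}}$ and $D\le dn$. The lemma therefore holds provided that
\[
\delta_1(4d)^{-d-1}(\Phi(n)-n)\ge4^{d+1}dn(2^d+dn+4).
\]
This is the requirement on $\Phi$. It involves only $d$, $\kappa$ and $n$, and in particular does not involve $k$.
\end{proof}

Lemmata \ref{Ltype1} and \ref{Ltypej} establish \eqref{goal}, and with it Proposition \ref{Pminor}.

\section{The circle method: Major arcs}\label{S5}

On the remaining arcs we have many variables to spare, and crude estimates suffice. Put $A=2\rho+6$ and $\calH=\max\{\calH_k(\alpha),\calH_d(\bbet)\}$.

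\begin{lemma}\label{Lmajor}
If $\alpha\notin\frm(1/2)$, then $T(\alpha,\bbet)\ll X^{s+\eps}\calH^{-A}$.
\end{lemma}

\begin{proof}
Write $\alpha=a/q+\gamma$ with $(a,q)=1$ and $H=\calH_k(\alpha)=\max\{q,qX^k|\gamma|\}\le X^{1/2}$. As in \cite[\S5]{BP}, we difference $d$ times to remove $\bG$. This gives
\[
|X^{-s}T(\alpha,\bbet)|^{2^d}\ll\prod_{i=1}^s\E_{|\bh|\le2X}\Bigl|X^{-1}\sum_{x\in I(\bh)}e(a_i\alpha\varphi_{\bh}(x))\Bigr|,
\]
where $\bh\in\Z^d$, the $I(\bh)$ are subintervals of $[-X,X]$, and $\varphi_{\bh}$ is the $d$-fold difference of $x^k$. This polynomial has degree $k-d$, and its leading coefficient is a constant multiple of $h_1\cdots h_d$. By the standard approximation and the bounds for complete sums and oscillatory integrals \cite[Theorems 7.1--7.3]{V}, the normalised inner sum is
\[
\ll\Bigl(\frac q{(q,h_1\cdots h_d)}\bigl(1+|\gamma h_1\cdots h_d|X^{k-d}\bigr)\Bigr)^{-1/k}+\frac HX.
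\]
All but a proportion $O(H^{-1/(4d)+\eps})$ of the $\bh$ satisfy $(h_l,q)\le H^{1/(4d)}$ and $|h_l|\ge XH^{-1/(4d)}$ for every $l$. Each average is therefore $O(H^{-1/(2k)})$. Since $s\ge k^2/2$, we obtain
\begin{equation}\label{Talpha}
T(\alpha,\bbet)\ll X^sH^{-k/2^{d+2}}.
\end{equation}

Now put $Q=\min\{X,\calH_d(\bbet)\}^{1/(2d)}$. As $\calH_d(\bbet)\le X^d$, we have $\calH\le\max\{H,Q\}^{2d^2}$. If $H>Q$, or if $Q$ is bounded, the lemma follows from \eqref{Talpha}. Otherwise apply Lemma \ref{Lcell} with $\psi=\alpha F$. No $b\le Q$ satisfies $\|bq^d\bbet\|\le QZ^{-d}$, since this would give $\calH_d(\bbet)\ll Q^{d+1}$. So Lemma \ref{Lbirch}(a) yields $T(\alpha,\bbet)\ll X^{s+\eps}Q^{-C/(2^dd\rho)}$, which suffices when $C$ is large.
\end{proof}

\begin{proposition}\label{Pmajor}
For some $\nu>0$ one has
\[
\int_{\T\setminus\frm(1/2)}\oint T(\alpha,\bbet)\d\bbet\d\alpha=X^{s-k-\rho d}\bigl(\mathfrak S\mathfrak J+O(X^{-\nu})\bigr),
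\]
where the singular series $\mathfrak S$ and the singular integral $\mathfrak J$ converge absolutely.
\end{proposition}

\begin{proof}
Put $\omega=1/A$. Let $\mathfrak P$ be the union of the disjoint boxes
\[
|\alpha-a/q|\le X^{\omega-k},\qquad|\bbet-\bb/q|\le X^{\omega-d}\qquad(q\le X^\omega,\ (q,a,\bb)=1).
\]
On $\mathfrak P$ we have $\alpha\notin\frm(1/2)$, and outside $\mathfrak P$ we have $\calH>X^{\omega/2}$. By \eqref{vol}, the set on which $\calH\le Q$ has measure $O(Q^{\rho+3}X^{-k-\rho d})$. Lemma \ref{Lmajor} and a dyadic decomposition therefore show that the points outside $\mathfrak P$ contribute $O(X^{s-k-\rho d-\omega})$.

Define
\[
S_q(a,\bb)=\E_{\bx\le q}\,e\Bigl(\frac{aF(\bx)+\bb\cdot\bG(\bx)}q\Bigr),\qquad
v(\gamma,\boldsymbol\theta)=\int_{[-1,1]^s}e(\gamma F(\bxi)+\boldsymbol\theta\cdot\bG(\bxi))\d\bxi.
\]
Splitting into residue classes gives
\begin{equation}\label{approx}
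X^{-s}T\Bigl(\frac aq+\frac\gamma{X^k},\frac{\bb}q+\frac{\boldsymbol\theta}{X^d}\Bigr)=S_q(a,\bb)v(\gamma,\boldsymbol\theta)+O\Bigl(\frac{q(1+|\gamma|+|\boldsymbol\theta|)}X\Bigr).
\end{equation}
As $\vol\mathfrak P\ll X^{-k-\rho d+(2\rho+3)\omega}$, the error term also contributes $O(X^{s-k-\rho d-\omega})$.

To complete the series and the integral, we compare \eqref{approx} with Lemma \ref{Lmajor} at other values of $X$, following Birch \cite{Bi}. First take $\gamma=0$, $\boldsymbol\theta=\mathbf 0$ and $X=q^{A+1}$. The reduced denominators of $a/q$ and $\bb/q$ have product at least $q$, so $\calH\ge q^{1/2}$. Next take $q=1$ and $X=R^{A+1}$, where $R=\max\{|\gamma|,|\boldsymbol\theta|\}$ is large, so that $\calH=R$. We obtain
\[
S_q(a,\bb)\ll q^{-\rho-3+\eps},\qquad v(\gamma,\boldsymbol\theta)\ll(1+|\gamma|+|\boldsymbol\theta|)^{-A+\eps}.
\]
Hence
\[
\mathfrak S=\sum_{q=1}^\infty\ \sum_{\substack{a,\bb\bmod q\\(q,a,\bb)=1}}S_q(a,\bb)\qquad\text{and}\qquad\mathfrak J=\int_{\R^{\rho+1}}v(\gamma,\boldsymbol\theta)\d\gamma\d\boldsymbol\theta
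\]
converge absolutely, and their tails beyond $X^\omega$ are $O(X^{-\omega/2})$.
\end{proof}

\section{The endgame}\label{S6}

The constants were chosen in the order $\delta$, $\Phi$, $C_2$, $C$, and each depends at most on $d$, $\rho$ and $\kappa$. Propositions \ref{Pminor} and \ref{Pmajor} together give \eqref{asymp} with $\mathcal C_{F,\bG}=\mathfrak S\mathfrak J$. Given absolute convergence, it is standard that $\mathfrak S$ is the product of the $p$-adic densities and $\mathfrak J$ is the real density, and that both are positive when there are non-singular local zeros (see \cite{BHB} or \cite[\S4]{BP}). This proves Theorem \ref{T2}.

If $\rho=1$ and $G$ is non-singular, then $\dim\calV^*(G)=0$, and the last hypothesis of Theorem \ref{T2} is automatic for large $k$. Since $\kappa$ is arbitrary, Theorem \ref{T1} follows. For Corollary \ref{C1} we use Theorem \ref{T1} when $k$ is large in terms of $d$, and \eqref{bhb} for the finitely many remaining values of $k$.

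\end{document}
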